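\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\nto}{\nrightarrow}
\newcommand{\remark}{\medskip\noindent{\bf Remark.\ }}

\begin{document}

\title{An integral test for extinction of the contact process
in a random environment}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In a random environment, rare favourable regions can sustain an infection
for so long that the contact process survives at every positive infection
rate. Klein (1994) showed that this does not happen on~$\Z^d$ if the
logarithms of the rates have a finite moment of order about~$4d^2$,
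whereas the known counterexamples have moments of all orders below~$d$.
In this paper, we close the gap. Let $U$ be the logarithm of one plus the
ratio of an infection rate to a recovery rate. Then there is an
extinction phase if
$\int_1^\infty\{u^d\PP[U>u]\}^{2/(d+1)}\,du/u<\infty$ and, under a mild
condition on the unfavourable tails, only then. Thus any moment of order
greater than~$d$ is enough, but, for $d\ge2$, a moment of order~$d$ is
not. The main tool is a bound on the mean extinction time, valid on every
graph and for all symmetric rates, which is obtained by comparing the
equilibria of returned processes.
\end{abstract}

{\it Running head:} Contact process in a random environment

\section{Introduction}

The spread of an infection through a heterogeneous population can be
modelled by a contact process~$\xi$, in which $\xi_t$ is the set of sites
infected at time~$t$, and whose transitions are
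\begin{equation}\label{model}
\begin{array}{lll}
 A\ \to\ A\setminus\{x\} &\mbox{at rate}\quad \delta_x, & x\in A;\\[1ex]
 A\ \to\ A\cup\{y\} &\mbox{at rate}\quad \sum_{x\in A}\lambda_{xy},\qquad
   & y\notin A,
\end{array}
\end{equation}
with $\delta_x>0$ and $\lambda_{xy}=\lambda_{yx}\ge0$. For the process in
a random environment on~$\Z^d$, one takes $\lambda_{xy}=\lambda w_{xy}$
for nearest neighbours, and $\lambda_{xy}=0$ otherwise. Here $\lambda>0$
is a parameter, the $\delta_x$ are copies of a random
variable~$\delta>0$, the edge weights $w_{xy}$ are copies of a random
variable~$w\ge0$, and all are independent. We use $\PP$ and~$\EE$ for the
environment, and $\pr$ and~$\E$ for the process in a given environment.
The first question about the model is whether it has an extinction phase,
that is, whether the infection dies out when $\lambda$ is small enough.
If $w/\delta$ is unbounded, then for every~$\lambda$ there are regions in
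which the process stays in apparent equilibrium for a very long time, and
the answer depends on whether these regions can relay the infection to
one another.

In one dimension, Liggett (1991) proved extinction when
$\EE\log(\lambda w/\delta)<0$. For general~$d$, Klein (1994) proved
extinction when $\EE\log^\beta(1+\lambda w/\delta)$ is small enough,
provided that
\begin{equation}\label{klein}
 \beta\ >\ 2d^2\Bigl(1+\sqrt{1+1/d}+\frac1{2d}\Bigr);
\end{equation}
in the plane, this asks for about twenty moments. In the other direction,
Andjel (1992) showed, for $d\ge2$, that no $\beta<d$ can suffice. Newman
\& Volchan (1996) proved that, if $d=1$, $w=1$, $\delta$ is bounded and
$u\PP[\log(1/\delta)>u]\to\infty$, then the process survives for
every~$\lambda>0$. As far as we know, the range between $d$
and~(\ref{klein}) has remained open.

We show that the answer is determined by the integral
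\begin{equation}\label{test}
 J_d(U)\ :=\ \int_1^\infty\bigl\{u^d\,\PP[U>u]\bigr\}^{2/(d+1)}\,\frac{du}u,
\end{equation}
evaluated at $U=\log(1+w/\delta)$. If it is finite, there is an
extinction phase. If it is infinite, and if $\log^+\delta$ and
$\log^+(1/w)$ are integrable, the process survives for every $\lambda>0$.
For instance, if $\PP[U>u]\asymp u^{-d}(\log u)^{-\alpha}$, the
borderline is at $\alpha=(d+1)/2$. We also show that, for the contact
process, (\ref{klein}) can be replaced by $\beta>d$.

Our starting point is the method of Barbour \& Pollett (2012). They study
a process that is eventually absorbed by returning it to life, compare
the equilibria that result from different ways of returning it by looking
at excursions from a single state, and relate equilibria to mean hitting
times by renewal. Here we return the contact process by means of
immigration, and we compare three such returned processes by decomposing
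at the visits to a single site. The comparison can be iterated, and it
bounds the mean extinction time by a sum over trees. When the underlying
graph is itself a tree, a recursion of this kind was found by Bhamidi,
Nam, Nguyen \& Sly (2021), using a permanently infected root and the
independence of the subtrees. On a graph with cycles there is no such
independence, and a correlation inequality in the style of van den Berg
\& Kahn (2001) takes its place.

The sum over trees converges for small~$\lambda$ if the greedy lattice
animals with weights distributed as~$U$ grow linearly. Cox, Gandolfi,
Griffin \& Kesten (1993) showed that $\EE U^d<\infty$ is necessary for
linear growth, and Martin (2002) that
$\int_0^\infty\PP[U>u]^{1/d}\,du<\infty$ is sufficient. In the setting of
last passage percolation, Ganguly, Ginsburg \& Nam (2024) used a
multi-scale construction of paths to show that the moment condition is
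not sufficient. We need the exact criterion, and prove that it is
$J_d(U)<\infty$.

The bound on the mean extinction time, Theorem~\ref{tree}, is proved in
Section~\ref{return}, and lattice animals are treated in
Section~\ref{animals}. Section~\ref{line} gives a condition for survival
along a single path, derived from a theorem of Liggett (1992). These are
combined in Section~\ref{random} to give the main result,
Theorem~\ref{main}.

\section{The return bound}\label{return}

In this section, the set~$V$ of sites is finite or countable, and the
rates in~(\ref{model}) are arbitrary. We use the graphical construction,
with independent Poisson processes of recovery marks at~$x$, of
rate~$\delta_x$, and of arrows from $x$ to~$y$, of rate~$\lambda_{xy}$.
An {\it infection path\/} moves forwards in time, avoids the recovery
marks, and follows finitely many arrows in each bounded time interval.
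The set~$\xi_t$ consists of the sites reached at time~$t$ by infection
paths from~$\xi_0$, and $\pr_A$ and~$\E_A$ refer to $\xi_0=A$. The
extinction time $\tau:=\sup\{t\colon \xi_t\ne\emptyset\}$ is the
increasing limit of the extinction times of the processes restricted to
finite subsets of~$V$.

Suppose that $V$ is finite, and let $\kappa=(\kappa_x,\,x\in V)$ be
non-negative. The {\it returned process\/} has the
transitions~(\ref{model}), and in addition each site~$x$ is infected from
outside at rate~$\kappa_x$. Since $\emptyset$ can be reached from every
state, this process has a unique equilibrium. Let $q(V,\kappa)>0$ be the
equilibrium probability of~$\emptyset$. The returned process is empty at
time~$0$ exactly when no infection path leads from an immigration event
to $V\times\{0\}$. Read backwards in time, infection paths again form the
process~(\ref{model}), because the rates are symmetric. Hence
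\begin{equation}\label{dual}
 q(V,\kappa)\ =\ \E_V W^\kappa_\infty,\qquad\mbox{where}\quad
 W^\kappa_t:=\exp\Bigl\{-\int_0^t\sum_{x\in\xi_s}\kappa_x\,ds\Bigr\},
\end{equation}
the expectation being for the process without immigration.

If $\kappa={\bf1}_{\{o\}}$ for some $o\in V$, the returned process
alternates between stays in~$\emptyset$, of mean~$1$, and excursions
starting from~$\{o\}$. Immigration can only lengthen an excursion, so
that the renewal theorem gives
\begin{equation}\label{renewal}
 1+\E_{\{o\}}\tau\ \le\ 1/q(V,{\bf1}_{\{o\}}).
\end{equation}

To compare the equilibria for different~$\kappa$, we need a correlation
inequality. It is a variant of those of van den Berg \& Kahn (2001) and
van den Berg, H\"aggstr\"om \& Kahn (2006), and the proof follows their
method.

\begin{lemma}\label{corr}
Let the edges of a finite directed graph be open independently, with
arbitrary probabilities. Write $A\nto X$ if there is no open path,
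including paths of length zero, from $A$ to~$X$. Then, for any sets of
vertices $A$, $B$ and $X\subset Y$,
\[
 \pr[A\nto X]\,\pr[B\nto Y]\ \le\ \pr[A\cap B\nto Y]\,\pr[A\cup B\nto X].
\]
\end{lemma}

\begin{proof}
We use induction on the number of edges. Suppose first that no edge
starts in $A\cap B$. If $A\cap B$ meets~$Y$, the left hand side is zero.
If not, then $\pr[A\cap B\nto Y]=1$, and the left hand side is at most
$\pr[A\nto X]\pr[B\nto X]\le\pr[A\cup B\nto X]$, by the Harris--FKG
inequality.

Otherwise, take an edge from some $v\in A\cap B$ to a vertex~$v'$, and
let $\pr'$ refer to the graph without it. For a set $S\ni v$, write
$S^0:=S$ and $S^1:=S\cup\{v'\}$. If the edge is closed with
probability~$r_0$ and open with probability~$r_1$, then
$\pr[S\nto X]=\sum_i r_i\pr'[S^i\nto X]$, and similarly for~$Y$. Now
$A^i\cap B^j\supset(A\cap B)^{i\wedge j}$ and
$A^i\cup B^j=(A\cup B)^{i\vee j}$, so that, by the induction hypothesis,
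\[
 \pr'[A^i\nto X]\,\pr'[B^j\nto Y]\ \le\
 \pr'[(A\cap B)^{i\wedge j}\nto Y]\,\pr'[(A\cup B)^{i\vee j}\nto X].
\]
Since also $r_ir_j=r_{i\wedge j}r_{i\vee j}$, the four functions theorem
of Ahlswede \& Daykin (1978), on the lattice $\{0,1\}$, completes the
induction.
\end{proof}

The next lemma compares a returned process with two others. In the first,
the immigration at~$z$ is switched off. In the second, $z$ is kept
permanently infected.

\begin{lemma}\label{compare}
Let $V$ be finite and $z\in V$, and set $V':=V\setminus\{z\}$. Let
$\kappa^0$ agree with~$\kappa$, except that $\kappa^0_z=0$, and define
$\kappa^1_y:=\kappa_y+\lambda_{zy}$ for $y\in V'$. Then
\[
 \frac1{q(V,\kappa)}\ \le\ \frac1{q(V,\kappa^0)}
   +\frac{\kappa_z}{\delta_z}\,\frac1{q(V',\kappa^1)}.
\]
\end{lemma}

\begin{proof}
Denote the three probabilities by $q$, $q_0$ and~$q_1$. For the process
on~$V$, and for $A\subset V$ and $B\subset V'$, define
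\[
 h(A):=\E_AW_\infty^{\kappa^0};\qquad
 g(B):=\E_B\bigl\{W_\infty^{\kappa^0}\,I[z\notin\xi_t\mbox{ for all }t]\bigr\}.
\]
By~(\ref{dual}), $h(V)=q_0$. Also $g(V')=q_1$, because a healthy $z$ is
infected at rate $\sum_{y\in\xi_t}\lambda_{yz}$. We first show that
\begin{equation}\label{ratio}
 h(A)\,q_1\ \le\ g(A\setminus\{z\})\,q_0\qquad\mbox{whenever } z\in A.
\end{equation}
Fix $t$, let $s:=t/n$ be small, and take the graph with vertices $(x,k)$,
$x\in V$, $0\le k\le n$, and one further vertex~$\partial$. For $k<n$,
let the edges from $(x,k)$ to $(x,k+1)$, to $(y,k+1)$, $y\ne x$, and
to~$\partial$ be open with probabilities $1-s\delta_x$, $s\lambda_{xy}$
and~$s\kappa_x^0$, respectively. Apply Lemma~\ref{corr} to the sets
$A\times\{0\}$ and $V'\times\{0\}$, with $X=\{\partial\}$ and
$Y=X\cup\{(z,k)\colon 0\le k\le n\}$. The sets of sites reached at
successive levels, killed when $\partial$ is reached, form a Markov chain
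with transition matrix $I+sQ+O(s^2)$. Here $Q$ is the generator of the
contact process killed at rate $\sum_{x\in\xi_t}\kappa^0_x$. Letting
$n\to\infty$ and then $t\to\infty$ thus gives
$h(A)g(V')\le g(A\setminus\{z\})h(V)$, which is~(\ref{ratio}).

Starting from~$V$, the process dies out, so that there is a last recovery
of~$z$. Decomposing according to its time gives
\begin{equation}\label{last}
 q\ =\ \delta_z\,\E_V\int_0^\infty W_t^\kappa\,I[z\in\xi_t]\,
        g(\xi_t\setminus\{z\})\,dt.
\end{equation}
Next, let $L_t$ be the time in $[0,t]$ for which $z$ is infected, so that
$W_t^\kappa=W_t^{\kappa^0}e^{-\kappa_zL_t}$. Writing
$1-e^{-\kappa_zL_\infty}=\kappa_z\int_0^\infty
e^{-\kappa_zL_t}I[z\in\xi_t]\,dt$, and using the Markov property at~$t$,
we find that
\begin{equation}\label{first}
 q_0-q\ =\ \kappa_z\,\E_V\int_0^\infty W_t^\kappa\,I[z\in\xi_t]\,h(\xi_t)\,dt.
\end{equation}
From (\ref{ratio})--(\ref{first}), it follows that
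$q_0-q\le(\kappa_z/\delta_z)\,q\,q_0/q_1$. Now divide by~$qq_0$.
\end{proof}

For a finite forest~$F$ whose vertices belong to~$V$, define
\[
 v(F)\ :=\ \prod_{\{x,y\}\ {\rm edge\ of}\ F}\lambda_{xy}
   \prod_{x\ {\rm vertex\ of}\ F}\delta_x^{-1},
\]
and let ${\cal T}_o$ be the set of finite trees that contain the
vertex~$o$.

\begin{theorem}\label{tree}
For any finite or countable~$V$, any rates as in~{\rm(\ref{model})} and
any $o\in V$,
\[
 \E_{\{o\}}\tau\ \le\ \sum_{F\in{\cal T}_o}v(F).
\]
\end{theorem}

\begin{proof}
By monotone convergence, we can take $V$ to be finite. Set
\[
 Z(V,\kappa)\ :=\ \sum_F v(F)\prod_{x\ {\rm root\ of}\ F}\kappa_x,
\]
where the sum is over all forests on subsets of~$V$ with one
distinguished root in each component, the empty forest contributing~$1$.
With the notation of Lemma~\ref{compare},
\[
 Z(V,\kappa)\ =\ Z(V,\kappa^0)+(\kappa_z/\delta_z)\,Z(V',\kappa^1).
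\]
Indeed, the first term accounts for the forests in which $z$ is not a
root. If $z$ is a root, delete it and declare its neighbours to be roots.
Each root~$y$ of the resulting forest then carries a factor $\kappa_y$ if
it was a root before, and a factor $\lambda_{zy}$ if it was not.

If $\kappa=0$, then $q(V,\kappa)=Z(V,\kappa)=1$. Lemma~\ref{compare}
therefore shows that $1/q(V,\kappa)\le Z(V,\kappa)$ in general, by
induction on~$|V|$ and, for given~$|V|$, on the number of sites with
$\kappa_x>0$. The theorem follows from~(\ref{renewal}).
\end{proof}

\remark
Each site contributes at most one factor $1/\delta_x$ to~$v(F)$. In the
usual comparison with a branching random walk, it contributes such a
factor at every visit, and a single small~$\delta_x$ makes the bound
infinite.

The theorem also applies when the disorder is in the degrees, as in
M\'enard \& Singh (2016). Take $\delta_x=1$, and rate~$\lambda$ on the
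edges of a locally finite graph. Suppose that, on all but finitely many
of the finite connected sets containing~$o$, the average of the degrees
is at most~$D$. In bond percolation with parameter $p=1/(D+1)$, the open
cluster of~$o$ is equal to a given tree spanning such a set, of size~$n$,
with probability at least $p^{n-1}(1-p)^{Dn}\ge e^{-1}(p/e)^{n-1}$. These
events are disjoint, so that $\E_{\{o\}}\tau<\infty$ for
$\lambda\le1/\{e(D+1)\}$.

\section{Greedy lattice animals}\label{animals}

Let $U_x$, $x\in\Z^d$, be independent copies of a random variable
$U\ge0$, and let $N(n)$ be the maximum of $\sum_{x\in A}U_x$ over
connected sets $A\ni0$ with at most $n$ elements. Write
\[
 \gamma:=2/(d+1);\qquad a_j:=2^{jd}\,\PP[U>2^j],\quad j\ge0.
\]
Since $\PP[U>u]$ is monotone in~$u$, the ratio of $1+J_d(U)$ to
$1+\sum_ja_j^\gamma$ is bounded above and below by constants depending
only on~$d$.

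A path has to bend in order to collect large weights, and weights of
different sizes require bending on different scales. The total amount of
bending is limited by an orthogonality relation, as in the travelling
salesman theorem of Jones (1990). To make this precise, let $M=2^m$, and
let $\Phi_M$ be the set of lattice walks $\phi\colon[0,M]\to\R^d$ with
$\phi(0)=\phi(M)=0$, with pauses allowed, linearly interpolated between
integer times. For a dyadic interval $I=[t_1,t_2]\subset[0,M]$ of length
$|I|\ge2$, with midpoint~$t_*$, put
\[
 \Delta_I\ :=\ \phi(t_*)-\tfrac12\{\phi(t_1)+\phi(t_2)\}.
\]
Then $\phi=\sum_I\Delta_I\Lambda_I$, where $\Lambda_I$ is the tent
function of height one on~$I$. The derivatives of the~$\Lambda_I$ are
orthogonal, so that
\begin{equation}\label{energy}
 4\sum_I|\Delta_I|^2/|I|\ =\ \int_0^M|\phi'(t)|^2\,dt\ \le\ M.
\end{equation}
With $\omega(s):=\min\{s^{-1/2},s^{-3/2}\}$, and for $1\le b\le\ell$,
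define
\[
 R(\phi)\ =\ R(\phi;\ell,b)\ :=\
   1+\frac M\ell+\frac1{b^2}\sum_I\omega(|I|/\ell)\,|\Delta_I|^2.
\]
The following lemma shows that $\phi$ can be covered by $O(R)$ tubes of
length~$\ell$ and width~$b$, and that such a cover can be described by
$O(R)$ bits.

\begin{lemma}\label{cover}
Given $M$, $\ell$ and~$b$, there are sets $S_\sigma\subset\Z^d$ and
numbers $H_\sigma\ge1$ such that
\[
 \sum_\sigma e^{-H_\sigma}\le1\qquad\mbox{and}\qquad
 |S_\sigma|\le CH_\sigma\,\ell b^{d-1},
\]
and such that the sites visited by any $\phi\in\Phi_M$ are contained in
some $S_\sigma$ with $H_\sigma\le CR(\phi)$. The constant $C$ depends
only on~$d$.
\end{lemma}

\begin{proof}
Let $D_I$ be the supremum over~$I$ of the distance between $\phi$ and the
affine function that agrees with it at the ends of~$I$. Starting
from $[0,M]$, bisect an interval~$I$ whenever $|I|>\ell$ or $D_I>b$.
Intervals of length one are never bisected. Since
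\[
 D_I\ \le\ \sum_k\ \max_{I'\subset I,\,|I'|=2^k}|\Delta_{I'}|,
\]
the Cauchy--Schwarz inequality gives
$D_I^2\le4\sum_{I'\subset I}(|I|/|I'|)^{1/2}|\Delta_{I'}|^2$, and hence
\[
 \sum_{|I|\le\ell}D_I^2\ \le\ 16\sum_{|I'|\le\ell}(\ell/|I'|)^{1/2}|\Delta_{I'}|^2
 \ \le\ 16\,b^2R(\phi).
\]
The number of bisections is thus at most
$2M/\ell+16R(\phi)\le18R(\phi)$.

At each point~$t$ of the resulting partition, let $\psi(t)\in\Z^d$ be a
nearest lattice point to $\phi(t)/b$. Label each bisected interval with
\[
 z_I\ :=\ 2\psi(t_*)-\psi(t_1)-\psi(t_2)\ \in\ \Z^d,
\]
noting that $|z_I|\le2|\Delta_I|/b+2\sqrt d$. Let $\sigma$ be the binary
tree of bisections together with these labels. It determines $\psi$,
because $\psi(0)=\psi(M)=0$. For each $\sigma$ that arises in this way,
let $S_\sigma$ be the set of sites within distance $(1+\sqrt d)b$ of the
polygon with vertices $b\psi(t)$. This set contains all the sites visited
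by~$\phi$. Put
\[
 H_\sigma\ :=\ 1+C_0\sum_{I\ {\rm bisected}}\{1+\log(1+|z_I|)\},
\]
where $C_0\ge1$ is such that
$\sum_{z\in\Z^d}\{e(1+|z|)\}^{-C_0}\le1/8$. There are at most $4^r$
binary trees with $r$ bisections, so that
$\sum_\sigma e^{-H_\sigma}\le2/e$. The polygon has at most $H_\sigma$
sides, each of length at most $\ell+b\sqrt d$, and this gives the bound
on~$|S_\sigma|$.

Finally, with $s=|I|/\ell$, and using $\log(1+y)\le1+y^2$, we have
\[
 1+\log(1+|z_I|)\ \le\ C+\log^+s+\omega(s)|\Delta_I|^2/b^2 .
\]
Since $\sum_I\log^+(|I|/\ell)\le CM/\ell$, it follows that
$H_\sigma\le CR(\phi)$.
\end{proof}

\begin{theorem}\label{linear}
If $J_d(U)\le J<\infty$, there is a constant $K=K(d,J)$ such that, almost
surely, $N(n)\le Kn$ for all large~$n$.
\end{theorem}

\begin{proof}
For $d=1$, we have $\EE U\le1+J$, and the strong law of large numbers
applies. So let $d\ge2$, in which case $\gamma<1$. Constants may now
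depend on $d$ and~$J$. Let $\theta_j$, $j\ge0$, be proportional to
$2^{-j/2}+\sum_i2^{-|i-j|/2}a_i^\gamma$, and such that
$\sum_j\theta_j=1$. Then $a_j^\gamma\le C\theta_j$ and
$\theta_{j+1}\le\sqrt2\,\theta_j$. Define
\[
 \ell_j:=2^j/\theta_j;\qquad b_j:=2^j/\sqrt{\theta_j};\qquad
 R_j(\phi):=R(\phi;\ell_j,b_j),
\]
so that $1\le b_j\le\ell_j$, and
\begin{equation}\label{scales}
 \ell_{j+1}\ge\sqrt2\,\ell_j;\qquad b_j^2=2^j\ell_j;\qquad
 \PP[U>2^j]\,\ell_jb_j^{d-1}=a_j\theta_j^{-1/\gamma}\le C.
\end{equation}
From the first two of these relations and from~(\ref{energy}), every
$\phi\in\Phi_M$ satisfies
\begin{equation}\label{budget}
 \sum_{j<m}2^jR_j(\phi)\ \le\ 2M+\sum_I\frac{|\Delta_I|^2}{|I|}
   \sum_j\min\Bigl\{\frac{|I|}{\ell_j},\frac{\ell_j}{|I|}\Bigr\}^{1/2}\ \le\ CM.
\end{equation}

Now apply Lemma~\ref{cover} with $\ell_j$ and~$b_j$. By~(\ref{scales}),
the number of $x\in S_\sigma$ with $U_x>2^j$ is binomial, with mean at
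most $C_1H_\sigma$. By the exponential Markov inequality, it exceeds
$(2C_1+1)H_\sigma+y$ with probability at most $e^{-H_\sigma-y}$. Let
$X_j(\phi)$ be the number of distinct sites with $U_x>2^j$ that are
visited by~$\phi$. Summing over~$\sigma$, we see that, for a
suitable~$C_2$ and any $y\ge0$, the event
\[
 E_{m,j}\ :=\ \{X_j(\phi)>C_2R_j(\phi)+y\ \mbox{ for some }\phi\in\Phi_M\}
\]
has probability at most~$e^{-y}$. It also has probability at most
$3^d2^{(m-j)d}a_j$, because it requires a site in $[-M,M]^d$ with
$U_x>2^j$. Take $y=C_3(m-j)$, with $C_3$ large enough. Then, for $j<m$,
\[
 \PP[E_{m,j}]\ \le\ e^{-(1-\gamma)y}\{3^d2^{(m-j)d}a_j\}^\gamma
   \ \le\ C2^{-(m-j)}a_j^\gamma,
\]
which is summable over all pairs $j<m$. Moreover, the probability that
$U_x>M$ for some $x\in[-M,M]^d$ is at most $3^da_m$, and this is summable
over~$m$.

Hence, almost surely, none of these events occurs when $m$ is large. If
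$U_x\le M$, then $U_x\le1+\sum_{j<m}2^jI[U_x>2^j]$. Thus, by
(\ref{budget}), the total weight of the sites visited by any
$\phi\in\Phi_M$ is then at most
\[
 M+\sum_{j<m}2^j\{C_2R_j(\phi)+C_3(m-j)\}\ \le\ CM.
\]
A connected set containing~$0$ with at most $n$ elements is covered by a
closed walk of at most $2n$ steps, so it remains only to choose
$M\in[2n,4n)$.
\end{proof}

For the converse, we construct heavy paths by successive refinement, in
the spirit of Ganguly, Ginsburg \& Nam (2024). Let $e_1$ be the first
coordinate vector. For a path~$\Gamma$, let $\Gamma^+$ denote the set of
sites from which $\Gamma$ steps in the direction~$e_1$.

\begin{lemma}\label{heavy}
Suppose that $J_d(U)=\infty$, and let $K$ and~$u_0$ be given. Then there
are an integer~$M$ and a random self-avoiding lattice path~$\Gamma$ from
$0$ to~$Me_1$, of at most $4dM$ steps, such that
\[
 \EE\sum_{x\in\Gamma^+}U_x\ \ge\ KM.
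\]
Apart from its last site, $\Gamma$ lies in the slab $\{0\le x_1<M\}$, and
it is determined by the variables $U_xI[U_x>u_0]$ in this slab.
\end{lemma}

\begin{proof}
Let $p_j:=\PP[2^j<U\le2^{j+1}]$, and now define
$\theta_j:=\min\{1,(2^{jd}p_j)^\gamma\}$. Because $\gamma\le1$, we have
$a_j^\gamma\le\sum_{i\ge j}2^{-(i-j)d\gamma}(2^{id}p_i)^\gamma$, and so
$\sum_j\theta_j=\infty$. Fix $\e\in(0,1)$, and put
$B:=8\e^{-(d-1)/(2d)}$. For $j$ such that $\theta_j>0$, let $\ell_j$ be
the smallest power of two that is at least $B2^j/\theta_j$, and let
$b_j:=\ell_j\sqrt{\e\theta_j}$. Then
\begin{equation}\label{room}
 \tfrac12\,p_j\ell_jb_j^{d-1}\ \ge\ \tfrac12B^d\e^{(d-1)/2}\ \ge\ 1.
\end{equation}

The indices with a given value $\ell_j=\ell$ are finite in number, and
satisfy $B2^j/\ell\le\theta_j<2B2^j/\ell$. Hence the largest of them
accounts for at least a quarter of their contribution to
$\sum_j\theta_j$, and we retain only this one. We then retain only the
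indices for which $\log_2\ell_j$ has a given parity, chosen so that the
sum still diverges, and discard those with
$2^j<\max\{u_0,\e^{-1/2}\}$. For those that remain, $b_j\ge1$, and any
two of the~$\ell_j$ differ by a factor of at least~$4$. Among them,
choose a finite set~$\cal J$ with
$1/\e\le\sum_{j\in\cal J}\theta_j\le2/\e$, and let
$M:=\max_{j\in\cal J}\ell_j$.

We build a piecewise affine function $f\colon[0,M]\to\R^{d-1}$, together
with a set of marked sites on its graph. Start with $f=0$, and take the
indices $j\in\cal J$ in decreasing order of~$\ell_j$. At stage~$j$, call
a dyadic interval~$I$ of length~$\ell_j$ {\it free\/} if no site marked
so far has its first coordinate in the interior of~$I$. For each
free~$I$, consider the sites $x=(t,y)$ with $t$ in the middle half of~$I$
and $|y-f(t)|_\infty\le b_j$; there are at least
$\frac12\ell_jb_j^{d-1}$ of them. Ask of each in turn whether
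$2^j<U_x\le2^{j+1}$, stopping at the first positive answer. If there is
one, at $(t,y)$, mark this site, and add to~$f$ the function that is zero
outside~$I$ and at its ends, equals $y-f(t)$ at~$t$, and is affine on
either side of~$t$ within~$I$. Sites marked earlier remain on the graph.

Each stage marks at most one site for each of its intervals, so at least
two thirds of the intervals are free at every stage. The sites considered
for a free interval have previously given only negative answers, and only
to questions about other values of~$j$. Given the past, they therefore
answer positively independently, each with probability at least~$p_j$.
By~(\ref{room}), each search succeeds with conditional probability at
least~$1/2$. The expected total weight of the marked sites is thus at
least
\[
 \sum_{j\in\cal J}\frac{M\,2^j}{3\ell_j}\ \ge\ \frac M{6B}\sum_{j\in\cal J}\theta_j
 \ \ge\ \frac M{48}\,\e^{-(d+1)/(2d)},
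\]
and this exceeds $KM$ if $\e$ is small enough.

On a free interval, $f'$ is constant before the addition, and the
derivative of the function added has integral zero. Hence each addition
increases $\int|f'|^2$ by at most $8(d-1)b_j^2/\ell_j$, and at the end
\[
 \int_0^M|f'(t)|^2\,dt\ \le\ 8(d-1)M\e\sum_{j\in\cal J}\theta_j\ \le\ 16(d-1)M.
\]
By the Cauchy--Schwarz inequality, the variations of the coordinates
of~$f$ add up to at most $4(d-1)M$. The marked sites have distinct first
coordinates, lying in $[2,M-2]$. Let $\Gamma$ visit $0$, the marked sites
and $Me_1$ in order of first coordinate. From each of them, it makes one
step in the direction~$e_1$, then corrects the other coordinates by a
shortest route, and then continues in the direction~$e_1$ until it is at
the next. This path has all the properties required.
\end{proof}

\remark
Concatenating the paths from successive slabs shows that
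$N(n)/n\to\infty$ almost surely when $J_d(U)=\infty$. Together with
Theorem~\ref{linear}, this proves that greedy lattice animals grow
linearly if and only if $J_d(U)<\infty$.

\section{Processes on a half line}\label{line}

We now show that a path that is heavy enough supports the infection on
its own. We use the following consequence of the survival criterion for
periodic environments in Liggett (1992). {\sl Consider the contact
process on~$\Z$ with recovery rate $\delta_k>0$ at~$k$, and with
infection rate $\lambda_k>0$ in both directions across the edge
$\{k,k+1\}$. If the rates have period~$p$, and if
\begin{equation}\label{liggett}
 \prod_{k=1}^p\frac{\delta_k(2\lambda_k+\delta_k+\delta_{k+1})}{\lambda_k^2}\ <\ 1,
\end{equation}
then the process survives.} (Liggett has two product conditions, one for
each direction, and (\ref{liggett}) implies both.)

For a process on $\{0,1,2,\ldots\}$, with positive rates denoted in the
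same way but not assumed to be periodic, define the gains and costs
\[
 g_k:=\log^+(1/\delta_k)+\log^+\lambda_k;\qquad
 c_k:=1+\log^+\delta_k+\log^+(1/\lambda_k).
\]

\begin{lemma}\label{survive}
Suppose that, for some~$c$ and for all large~$n$,
\[
 \sum_{k\le n}c_k\ \le\ cn\qquad\mbox{and}\qquad\sum_{k<n}g_k\ \ge\ 20cn.
\]
Then $\pr_{\{0\}}[\tau=\infty]>0$.
\end{lemma}

\begin{proof}
Note that $c\ge1$, and take $n$ large. Let $\tau_n$ be the extinction
time of the process restricted to the block $\{0,\ldots,n\}$, started
with the whole block infected. Form a periodic environment on~$\Z$ by
placing copies of the block end to end, joined by edges of rate
$\eta:=e^{-8cn}$. Using
\[
 2\lambda_k+\delta_k+\delta_{k+1}\ \le\
   4(\lambda_k\vee1)(\delta_k\vee1)(\delta_{k+1}\vee1),
\]
the logarithm of the product in~(\ref{liggett}) is seen to be at most
\[
 3\sum_{k\le n}c_k-\sum_{k<n}g_k+2\log(1/\eta)\ \le\ -cn,
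\]
so that the periodic process survives.

On the other hand, given an arrow into a block, start the process
restricted to that block from the fully infected state at the time of the
arrow. Call the arrows that leave the block during the lifetime of this
process the offspring of the given arrow. By the strong Markov property,
the mean number of offspring is $2\eta\E\tau_n$. The successive arrows
between blocks used by an infection path form a line of descent. Hence,
if $2\eta\E\tau_n<1$, the process started from any finite set would die
out. It follows that $\E\tau_n\ge\frac12e^{8cn}$.

Returning the block to the fully infected state at the times
$t,2t,\ldots$ shows that $\pr[\tau_n>kt]\le\pr[\tau_n>t]^k$, and hence
that $\pr[\tau_n\le t]\le t/\E\tau_n$; this observation is also used by
Mountford, Mourrat, Valesin \& Yao (2016). Let $t_n:=e^{7cn}$. Except
with probability at most $2e^{-cn}$, there is thus an infection
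path~$P_n$ in $\{0,\ldots,n\}$ that lasts from time~$0$ to time~$t_n$.

A path at~$k$ meets an arrow across a given adjacent edge~$i$, before any
recovery mark and within unit time, with probability
\[
 \frac{\lambda_i}{\lambda_i+\delta_k}(1-e^{-\lambda_i-\delta_k})\ \ge\
 \frac{\lambda_i}{1+\lambda_i+\delta_k}\ \ge\
 \frac{\lambda_i\wedge1}{3(\delta_k\vee1)}.
\]
So a given time interval of length~$4n$ contains an infection path from
$0$ to~$2n$ and back to~$0$ with probability at least
$\exp\{-2\log3\sum_{k\le2n}c_k\}\ge e^{-5cn}$. Disjoint time intervals
are independent. Hence there is such a round trip between the times
$t_{n/2}$ and~$t_n$, except with probability at most
$\exp\{-e^{2cn}/(16n)\}$.

By the Borel--Cantelli lemma, the paths $P_n$ and the round trips almost
surely exist for all large powers of two~$n$. Two infection paths on a
line cannot change order without meeting. The outward part of the round
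trip therefore meets~$P_n$, and its homeward part meets~$P_{2n}$. We can
thus pass from $P_n$ to~$P_{2n}$ during $[t_{n/2},t_n]$, for each such~$n$
in turn, and this gives an infection path that lasts for ever. So the
process started from some single site survives with positive probability.
All rates being positive, the same is true starting from~$0$.
\end{proof}

\section{Processes in a random environment}\label{random}

We come back to the process on~$\Z^d$ described in the introduction. The
results of the previous sections now give the following theorem.

\begin{theorem}\label{main}
Let $d\ge1$, and let $J_d$ be as in~{\rm(\ref{test})}.
\begin{enumerate}
\item[\rm(i)] If $J_d(\log(1+w/\delta))<\infty$, there is a non-random
$\lambda_0>0$ such that, for $\lambda<\lambda_0$ and in almost every
environment, $\E_A\tau<\infty$ for all finite $A\subset\Z^d$.
\item[\rm(ii)] For each $\beta>d$, there is an $\e=\e(d,\beta)>0$ such
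that the same conclusion holds whenever
$\EE\log^\beta(1+\lambda w/\delta)\le\e$.
\item[\rm(iii)] If $J_d(\log(1+w/\delta))=\infty$, and if
\begin{equation}\label{side}
 \EE\log^+\delta+\EE\log^+(1/w)\ <\ \infty,
\end{equation}
then, for every $\lambda>0$ and in almost every environment,
$\pr_{\{0\}}[\tau=\infty]>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
For Part~(i), take $s:=\lambda$ and $U:=\log(1+w/\delta)$. For Part~(ii),
take $s:=\e^{1/\beta}\le1$ and $U:=s^{-1}\log(1+\lambda w/\delta)$; then
$\PP[U>u]\le u^{-\beta}$, so that $J_d(U)\le1/\{\gamma(\beta-d)\}$. In
both cases, $\lambda w/\delta\le se^U$, and $J_d(U)$ has a bound that
does not involve~$s$.

For each of the $2d$ unit vectors~$e$, let $U_{x,e}$ be defined as~$U$,
using $w_{x,x+e}$ and~$\delta_x$. For fixed~$e$, these variables are
independent and identically distributed. In a tree $F\in{\cal T}_0$ with
$n$ vertices, pair each vertex other than~$0$ with the edge that leads
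from it towards~$0$. This gives
\[
 v(F)\ \le\ \delta_0^{-1}s^{n-1}\exp\Bigl\{\sum_e\sum_{x\in F}U_{x,e}\Bigr\}
   \ \le\ \delta_0^{-1}s^{n-1}e^{2dKn},
\]
almost surely for all large~$n$, by Theorem~\ref{linear}. There are at
most $(2d)^{2n}$ such trees in the lattice. Hence the sum in
Theorem~\ref{tree} is finite if $s<(2d)^{-2}e^{-2dK}$. By translation
invariance, and because $\E_A\tau\le\sum_{x\in A}\E_{\{x\}}\tau$, Parts
(i) and~(ii) follow.

For Part~(iii), fix $\lambda>0$. Since
$\log(1+w/\delta)\le\log2+\log^+(1/\delta)+\log^+w$ and $\gamma\le1$, at
least one of $J_d(\log^+(1/\delta))$ and $J_d(\log^+w)$ is infinite. Take
$U_x:=\log^+(1/\delta_x)$ if the first is, and $U_x:=\log^+w_{x,x+e_1}$
otherwise. Choose $u_0>0$ such that $\PP[U_x\le u_0]\ge1/2$. Apply
Lemma~\ref{heavy} in each of the slabs $\{iM\le x_1<(i+1)M\}$, $i\ge0$,
and concatenate the paths. This gives an infinite self-avoiding path
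starting from~$0$, along which we define $g_k$ and~$c_k$ as in
Section~\ref{line}. The triples consisting of the number of steps, the
total gain and the total cost in each slab are independent and
identically distributed.

Condition on all the variables $U_xI[U_x>u_0]$, which determine the path.
If $U_x>u_0$, the quantity $\delta_x$ or $w_{x,x+e_1}$ that defines $U_x$
has $\log^+\delta_x=0$ or $\log^+(1/w_{x,x+e_1})=0$, respectively. If
not, this quantity has been conditioned on an event of probability at
least~$1/2$. The rest of the environment is unaffected. Thus each $c_k$
has conditional mean at most
\[
 \bar c\ :=\ 1+\log^+(1/\lambda)+2\EE\log^+\delta+2\EE\log^+(1/w),
\]
which does not depend on~$K$. At a site $x\in\Gamma^+$, the gain is at
least $U_x-\log^+(1/\lambda)$. By the strong law of large numbers, we
therefore have
\[
 \limsup_{n\to\infty}\frac1n\sum_{k\le n}c_k\ \le\ \bar c;\qquad
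 \liminf_{n\to\infty}\frac1n\sum_{k<n}g_k\ \ge\ \frac K{4d}-\log^+(1/\lambda),
\]
almost surely. For $K$ large enough, Lemma~\ref{survive} applies with
$c=\bar c+1$. The process restricted to the path then survives with
positive probability, and hence so does the process on~$\Z^d$.
\end{proof}

\remark
Under~(\ref{side}), and in particular if $w$ is constant and $\delta$ is
bounded, there is thus an extinction phase if and only if $J_d(U)<\infty$
for $U=\log(1+w/\delta)$. For $d=1$, this is just $\EE U<\infty$. In that
case, extinction was proved by Liggett (1991), and Part~(iii) weakens the
tail condition of Newman \& Volchan (1996) to the divergence of the mean.
For $d\ge2$, H\"older's inequality shows that
$\EE\{U^d(\log^+U)^\alpha\}<\infty$ is enough for an extinction phase if
$\alpha>(d-1)/2$. On the other hand, if $w=1$, $\delta\le1$ and
$\PP[U>u]\asymp u^{-d}(\log u)^{-(d+1)/2}$, then $\EE U^d<\infty$, and yet
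the process survives for every $\lambda>0$. Since
$\EE\log^d(1+\lambda w/\delta)\to0$ as $\lambda\to0$ in this example,
Part~(ii) fails for $\beta=d\ge2$.

Condition~(\ref{side}) is used only to control the cost of the
unfavourable sites and edges along the path. For $d\ge2$, it can probably
be weakened by steering the path around them, but we have not done so.
Klein's theorem also covers the unoriented percolation process on
$\Z^d\times\R$. Our argument uses the Markov property in time, and does
not apply to that process as it stands.

\end{document}
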